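\documentclass[a4paper,11pt]{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand\eps{\varepsilon}
\newcommand\E{\mathbb{E}}
\newcommand\Z{\mathbb{Z}}
\newcommand\N{\mathbb{N}}
\newcommand\C{\mathbb{C}}
\newcommand\F{\mathbb{F}}
\newcommand\cA{\mathcal{A}}
\newcommand\cD{\mathcal{D}}
\newcommand\cE{\mathcal{E}}
\newcommand\cG{\mathcal{G}}
\newcommand\cV{\mathcal{V}}
\newcommand\Kl{\mathrm{Kl}}
\newcommand{\Mod}[1]{\ (\mathrm{mod}\ #1)}

\begin{document}
\title[Multiplicative functions at arbitrary shifts]{Value patterns and twisted correlations of multiplicative functions at arbitrary shifts}
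\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\omega(n)$ count the distinct prime factors of $n$. We prove that, for every $k$, any $k$ distinct integers of size at most $x$ can be translated by a common amount $n\le x^{1-c}$ so that $\omega$ takes exactly prescribed values on them. The values may be chosen independently anywhere between $C$ and $c\log x/\log\log x$, where $C,c>0$ depend only on $k$. The same holds for general linear forms. In particular, every tuple of sufficiently large integers occurs infinitely often as $(\omega(n+1),\dots,\omega(n+k))$. The method also shows that, for all $k$ and $q$, each of the $q^k$ patterns of $\omega$ modulo $q$ has positive lower density; Tao and Ter\"av\"ainen proved this for $k=q=3$. Secondly, we obtain cancellation in $\sum_{n\le x}K(n)f_1(n+h_1)\cdots f_k(n+h_k)$ for any number of arbitrary $1$-bounded multiplicative functions, uniformly in the shifts, when $K$ is a Kloosterman sum or a similar function modulo a prime $q\le x^{2-\eps}$. Both proofs dilate the pattern into a configuration that has many more copies of the pattern than it has points, and then apply a union bound.
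\end{abstract}
\maketitle

\section{Introduction}

Given an arithmetic function $a$ and distinct integers $h_1,\dots,h_k$, one may ask which tuples arise as
\[
(a(n+h_1),\dots,a(n+h_k)).
\]
When $h_i=i$ these are the \emph{value patterns} of $a$ studied by Tao and Ter\"av\"ainen \cite{TTvalue}. If $a(n)$ is read off from the factorisation of $n$, the expectation is that the coordinates behave independently apart from congruence conditions. The conjectures of Chowla, Elliott and Dickson are forms of this expectation for fixed shifts. The Goldbach conjecture is a form of it in which a shift is as large as the variable.

A great deal is now known for $k=2$. Following Tao's logarithmically averaged theorem \cite{Tao}, the two-point Chowla and Elliott conjectures were proved with ordinary averages in \cite{OpenAI}, and sharper bounds were given by Lichtman \cite{Lichtman} and Hughes \cite{Hughes}. For $k\ge3$ the main tool has been the entropy decrement argument \cite{Tao,TTstructure,TTvalue}. It is designed for fixed shifts, long logarithmic averages and sets of positive density, and in general it leads to the local Gowers uniformity conjecture (see \cite{MRTTZ}).

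Here we prove two theorems that hold for every $k$, at every scale, and for shifts that may be as large as the variable.

\subsection{Patterns of the number of prime factors}

By a \emph{primitive form} we mean a polynomial $an+b$ with $a,b$ coprime integers and $a\ne0$. We put $\omega(-n)\coloneqq\omega(n)$.

\begin{theorem}[Main theorem on value patterns]\label{thm:main}
For every $k\ge1$ there are $C,c>0$ with the following property. Let $x\ge C$, and let $L_i(n)=a_in+b_i$, $1\le i\le k$, be pairwise non-proportional primitive forms with
\begin{equation}\label{eq:forms}
|a_i|\le x^c,\qquad |b_i|\le x.
\end{equation}
Let $r_1,\dots,r_k$ be integers with
\begin{equation}\label{eq:range}
C\le r_i\le c\,\frac{\log x}{\log\log x}.
\end{equation}
Then there are at least $x^{1/4}$ positive integers $n\le x^{1-c}$ such that
\[
L_i(n)\ne0\quad\text{and}\quad\omega(L_i(n))=r_i\qquad\text{for all }1\le i\le k.
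\]
\end{theorem}

Since $\omega(m)\ll\log m/\log\log m$, the range \eqref{eq:range} is best possible up to the values of $C$ and $c$. Sieve methods give values of $n$ for which all the $\omega(L_i(n))$ are bounded. The point of the theorem is that each of them can be fixed exactly. We record two special cases.

\begin{corollary}[Value patterns of $\omega$]\label{cor:consecutive}
For every $k\ge1$ there are $C,c>0$ such that, for any integers $r_1,\dots,r_k\ge C$, the system
\[
\omega(n+1)=r_1,\quad\dots,\quad\omega(n+k)=r_k
\]
has a solution in $[X,X+X^{1-c}]$ for every large integer $X$. Its least solution is at most $\exp(O_k(r\log r))$, where $r\coloneqq\max_i r_i$.
\end{corollary}

\begin{corollary}[A three-term Goldbach problem]\label{cor:goldbach}
There is an absolute constant $C$ such that, for any integers $r_1,r_2,r_3\ge C$ and every large integer $N$, some $0<n<N$ satisfies
\[
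\omega(n)=r_1,\qquad\omega(N-n)=r_2,\qquad\omega(N+n)=r_3.
\]
\end{corollary}

For two consecutive integers, Heath-Brown \cite{HB} showed that the divisor function takes equal values infinitely often, and Schlage-Puchta \cite{SP} did the same for $\omega$. Goldston, Graham, Pintz and Y{\i}ld{\i}r{\i}m \cite{GGPY} obtained $\omega(n)=\omega(n+1)=r$ infinitely often for each $r\ge3$. For longer strings there are strong upper bounds, due to Tao and Ter\"av\"ainen \cite{TTquant} and Lau \cite{Lau}, but these do not determine the values.

If we prescribe the values only modulo $q$, we get a set of positive density.

\begin{theorem}[Value patterns of $\omega$ modulo $q$]\label{thm:mod}
Let $k,q\ge1$, let $L_1,\dots,L_k$ be pairwise non-proportional primitive forms, and let $\rho_1,\dots,\rho_k\in\Z/q\Z$. Then the set
\[
\{n\in\N:\ \omega(L_i(n))\equiv\rho_i\Mod q\text{ for all }1\le i\le k\}
\]
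has positive lower density.
\end{theorem}

For consecutive integers and $k=q=3$ this is the $\omega$ case of \cite[Theorem 1.3]{TTvalue}. Patterns with pairwise coprime moduli in the different coordinates were treated in \cite[Theorem 1.13]{TTstructure}. Our proof uses no results on correlations of multiplicative functions.

\subsection{Correlations with trace functions}

The orthogonality criterion of Daboussi, K\'atai \cite{Katai} and Bourgain--Sarnak--Ziegler \cite{BSZ} says that a sequence whose dilates are pairwise uncorrelated is orthogonal to every bounded multiplicative function. Our second theorem is an analogue for products of shifted multiplicative functions, in which pairwise decorrelation is replaced by joint independence.

\begin{definition}[Generic functions]\label{def:generic}
Let $q$ be a prime and $B\ge1$. A function $K\colon\F_q\to\C$ is \emph{$B$-generic} if $|K|\le B$ and there is a set $\cA$ of at most $B$ affine bijections of $\F_q$, containing the identity, with the following property. Whenever $m\ge1$ and $\phi_1,\dots,\phi_m$ are affine bijections of $\F_q$ with $\phi_1\phi_j^{-1}\notin\cA$ for all $j\ge2$, one has
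\[
\Big|\sum_{t\in\F_q}K_1(\phi_1(t))\cdots K_m(\phi_m(t))\,e(ut/q)\Big|\le B^m\sqrt q
\]
for all $u\in\F_q$ and all $K_1,\dots,K_m\in\{K,\overline K\}$.
\end{definition}

We extend multiplicative functions to $\Z$ by $f(-n)\coloneqq f(n)$ and $f(0)\coloneqq1$, and we write
\[
\delta\coloneqq1-\frac{1+\log\log2}{\log2}=0.086\ldots.
\]

\begin{theorem}[Main theorem on correlations]\label{thm:corr}
Let $k,B\ge1$ and $\eps>0$. Let $q\ge3$ be a prime, let $K\colon\F_q\to\C$ be $B$-generic, and let $x\ge q^{1/2+\eps}$. Then
\[
\sum_{n\le x}K(n)f_1(n+h_1)\cdots f_k(n+h_k)\ll_{k,B,\eps}\frac{x}{(\log\log q)^{\delta/2}}
\]
for all multiplicative functions $f_i$ with $|f_i|\le1$ and all integers $h_i$ with $|h_i|\le\min(x,q)$.
\end{theorem}

\begin{corollary}[Kloosterman sums and characters]\label{cor:trace}
The bound of Theorem \ref{thm:corr} holds for
\begin{itemize}
\item[(i)] $K(n)=\Kl_2(n;q)\coloneqq q^{-1/2}\sum_{t\in\F_q^\times}e((nt+t^{-1})/q)$, with $B=8$;
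\item[(ii)] $K(n)=\chi(P(n))$, where $\chi$ is a non-principal character modulo $q$ and $P\in\F_q[X]$ has a simple root outside $\F_q$, with $B=2\deg P$.
\end{itemize}
\end{corollary}

For $k=1$ and the M\"obius function, sums of this kind were bounded by Fouvry, Kowalski and Michel \cite{FKMprimes} for $x\ge q^{3/4+\eps}$, and by Korolev and Shparlinski \cite{KS} for $x\ge q^{1/2+\eps}$. Their savings are larger than ours, but their bilinear decompositions use the multiplicativity of a single factor. Theorem \ref{thm:corr} gives, for instance,
\[
\sum_{n<q}\Kl_2(n;q)\,\mu(n)\mu(n+1)\mu(n+2)\mu(q-n)=o(q).
\]

We stress what is not proved here. We do not obtain Theorems \ref{thm:main} and \ref{thm:mod} for prime factors counted with multiplicity, and we cannot remove the twist in Theorem \ref{thm:corr}. So our results do not settle Chowla's conjecture, or the conjecture of De Koninck and Doyon on largest prime factors discussed in \cite{TTvalue}. Section \ref{sec:obstructions} explains the limitation.

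\subsection{Proof strategy}

Take $L_i(n)=n+h_i$ for simplicity. Multiplying the pattern by $d$ and writing $m=dn$ turns it into
\begin{equation}\label{eq:dilate}
(m+dh_1,\dots,m+dh_k),\qquad d\mid m.
\end{equation}
Copies with different $d$ can share points. Suppose that we have a family of copies whose number greatly exceeds the number of points involved. The unknown arithmetic information lives on the points. If we can attach an independent source of randomness to each copy, a union bound will handle all possible values of the unknowns at once.

For Theorem \ref{thm:main} we index the copies by $j$ in a box $\{1,\dots,M\}^k$, with
\[
d=d_0+\sum_l u_lj_l,\qquad m=y-\sum_lh_lu_lj_l.
\]
The $i$th point of \eqref{eq:dilate} is then independent of $j_i$, so there are $M^k$ copies and only $kM^{k-1}$ points. A sieve ensures that most points have $O_k(\log M)$ prime factors beyond those we put there. The randomness is of our own making. A prime $p\mid d$ divides all points of its copy whether or not it divides $n+h_i$. By choosing $n$ modulo $p$ we can therefore alter $\omega(n+h_i)$ for one copy without affecting any other. Each copy makes a random guess at the unknown numbers of prime factors of its points, and is adjusted so that it succeeds if the guess is right. Some guess always is.

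For Theorem \ref{thm:corr} we use all $d\in(D,2D]$ that are free of very small primes. There are few points because, as Erd\H{o}s \cite{Erdos} proved, few integers have a divisor in $(D,2D]$. The randomness comes from the values $K(m/d)$.

Several ingredients have precedents. For $k=2$, finite configurations of dilated patterns go back to Heath-Brown \cite{HB} and Hildebrand \cite{Hildebrand}, and prime powers are used to adjust values in \cite{HB,SP,GGPY}. The box is a standard sum-difference configuration (compare \cite{KT}). Its case $M=2$, with prime dilations, is used by Tao and Ter\"av\"ainen \cite{TTquant} to prove that $\sum\omega(n)/2^n$ is irrational. The guessing step is a variant of the hat guessing games of \cite{hats}. Composite dilations confined to a short range are used in \cite{OpenAI} to avoid logarithmic averaging.

\subsection{Notation}

We write $[M]\coloneqq\{1,\dots,M\}$ and $e(\theta)\coloneqq e^{2\pi i\theta}$. The letter $p$ denotes a prime, $\E_{y\in P}$ is the average over a finite set $P$, and $|P|$ is its cardinality. The lower density of $A\subset\N$ is $\liminf_{X\to\infty}|A\cap[1,X]|/X$. Subscripts on $O$ and $\ll$ indicate parameters on which the implied constant may depend.

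\section{A guessing lemma and a sieve lemma}

Given $k\ge1$ and $M\ge2$, put
\[
\cE\coloneqq[M]^k,\qquad E\coloneqq M^k.
\]
For $j\in\cE$ and $i\in[k]$, let $v_i(j)$ be the \emph{line} through $j$ in direction $i$, that is, the set of elements of $\cE$ agreeing with $j$ outside the $i$th coordinate. Let $\cV$ be the set of all lines, so that $V\coloneqq|\cV|=kM^{k-1}$.

\begin{lemma}[Guessing lemma]\label{lem:guess}
Let $R\ge1$ be an integer with
\begin{equation}\label{eq:MR}
M>2k(R+1)^k\log(R+2),
\end{equation}
and let $\cE_0\subset\cE$ satisfy $|\cE_0|\ge3E/4$. Then there are numbers $\gamma_{j,i}\in\{0,\dots,R\}$, for $j\in\cE_0$ and $i\in[k]$, with the following property. If $\kappa\colon\cV\to\Z_{\ge0}$ exceeds $R$ on at most $V/(4k)$ lines, then there is $j\in\cE_0$ with $\kappa(v_i(j))=\gamma_{j,i}$ for all $i\in[k]$.
\end{lemma}

\begin{proof}
We may replace $\kappa$ by $\min(\kappa,R+1)$, which leaves at most $(R+2)^V$ functions to consider. Fix one of them. The lines on which $\kappa>R$ cover at most $MV/(4k)=E/4$ elements of $\cE$. Hence at least $E/2$ elements $j\in\cE_0$ have $\kappa(v_i(j))\le R$ for all $i$.

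Choose the $\gamma_{j,i}$ independently and uniformly at random. Each of these $j$ has the required property with probability $(R+1)^{-k}$, independently of the others. So the probability that the conclusion fails for some $\kappa$ is at most
\[
\exp\Big(\frac{kE}{M}\log(R+2)-\frac{E}{2(R+1)^k}\Big),
\]
which is less than $1$ by \eqref{eq:MR}.
\end{proof}

The next lemma is a standard consequence of the sieve. We give the proof because we need it uniformly in the coefficients.

\begin{lemma}[Few prime factors]\label{lem:sieve}
There is an absolute constant $C_0\ge1$ with the following property. Let $U\ge1$, let $T$ be large enough in terms of $U$, and let $I$ be an interval of length $T$. Let $\ell_1,\dots,\ell_U$ be primitive forms bounded in absolute value by $T^{10}$ on $I$. Then there are at least $T^{1/2}$ integers $t\in I$ at which no $\ell_v$ vanishes and
\[
\sum_{v=1}^U\omega(\ell_v(t))\le C_0U\log(2U).
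\]
\end{lemma}

\begin{proof}
Put $u\coloneqq C_1U$ for a large absolute constant $C_1$, and $z\coloneqq T^{1/(4u)}$. Let $\mathcal P$ be the set of primes in $(2U,z)$. Call $t\in I$ \emph{sifted} if no prime of $\mathcal P$ divides $\prod_v\ell_v(t)$. As the forms are primitive, this product has $\nu(p)\le U$ roots modulo $p$. By Mertens' theorem, for $2\le w<w'$ we have
\[
\prod_{\substack{w\le p<w'\\p\in\mathcal P}}\Big(1-\frac{\nu(p)}p\Big)^{-1}\le K_0\Big(\frac{\log w'}{\log w}\Big)^{2U},\qquad K_0=e^{O(U)}.
\]
In particular $\mathfrak S\coloneqq\prod_{p\in\mathcal P}(1-\nu(p)/p)\gg_U(\log T)^{-2U}$.

Let $m\le T^{1/4}$ have no prime factor in $\mathcal P$. We apply the fundamental lemma \cite[Theorem 6.9]{FI} in dimension $2U$, with level $z^u=T^{1/4}$ and $u\ge18U+1$. It shows that the number of sifted $t$ in a given class modulo $m$ is
\[
\big(1+\theta e^{18U-u}K_0^{10}\big)\frac{\mathfrak ST}{m}+O\Big(\sum_{d\le T^{1/4}}U^{\omega(d)}\Big)
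\]
for some $|\theta|\le1$. The last term is $O_U(T^{1/3})$, and $e^{18U-u}K_0^{10}\le1/2$ if $C_1$ is large enough.

Let $\mathcal S$ be the set of sifted $t$ at which no $\ell_v$ vanishes. Taking $m=1$ gives $|\mathcal S|\ge\mathfrak ST/3\ge2T^{1/2}$. Taking $m=p$ shows that a prime $p\le T^{1/4}$ outside $\mathcal P$ divides $\ell_v(t)$ for a proportion at most $6/p$ of the $t\in\mathcal S$. Each $\ell_v(t)$ has at most $40$ prime factors above $T^{1/4}$. Therefore
\[
\E_{t\in\mathcal S}\,\omega(\ell_v(t))\le40+\sum_{p\le2U}\frac6p+\sum_{z\le p\le z^u}\frac6p\ll\log(2U).
\]
Summing over $v$ and using Markov's inequality, we see that at least half of the $t\in\mathcal S$ have the required property.
\end{proof}

\section{The main theorem on value patterns}

Fix $k$. For $M\ge2$ set
\begin{equation}\label{eq:parameters}
R\coloneqq\lceil4kC_0\log(2kE)\rceil,\qquad s\coloneqq2kR,\qquad\eta\coloneqq\frac1{10E},\qquad c\coloneqq\frac{\eta}{4k}.
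\end{equation}
Since $R\ll_k\log M$, condition \eqref{eq:MR} holds once $M$ is large enough in terms of $k$. Fix such an $M$. In this section implied constants may depend on $k$ and $M$, and $C$ is large enough in terms of $k$ and $M$.

\subsection{Construction of the configuration}

\begin{proposition}[Configuration]\label{prop:config}
Let $x\ge C$, and let $L_i$ and $r_i$ be as in Theorem \ref{thm:main}. There are integers $d_j,m_j$ for $j\in\cE$, linear polynomials $N_v\in\Z[y]$ for $v\in\cV$, and a set $\cE_0\subset\cE$ with $|\cE_0|\ge3E/4$, such that the following hold with $n_j(y)\coloneqq(y+m_j)/d_j$.
\begin{itemize}
\item[(i)] We have $x^\eta\le d_j\le3x^\eta$, $|m_j|\le x^{1+\eta/3}$ and $(d_j,a_1\cdots a_k)=1$.
\item[(ii)] We have $d_jL_i(n_j(y))=N_{v_i(j)}(y)$ for all $i\in[k]$ and $j\in\cE$.
\item[(iii)] For any numbers $\gamma_{j,i}\in\{0,\dots,R\}$ there is a class $y_0\Mod Q$ with $Q\le x^{1/3}$ on which every $n_j(y)$ is an integer. If $y$ lies in this class and no $N_v(y)$ vanishes, then
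\begin{equation}\label{eq:count}
\omega\big(L_i(n_j(y))\big)=r_i+\kappa_y(v_i(j))-\gamma_{j,i}\qquad(j\in\cE_0,\ i\in[k]),
\end{equation}
where $\kappa_y(v)$ is the number of primes $p\nmid Q$ dividing $N_v(y)$.
\end{itemize}
\end{proposition}

\begin{proof}
\emph{Step 1: the box.} The rationals $\beta_i\coloneqq b_i/a_i$ are distinct. Put $W\coloneqq(k+1)E^2+1$, and choose $(w_1,\dots,w_k)\in[W]^k$ so that
\begin{itemize}
\item the numbers $\sigma_j\coloneqq\sum_lw_lj_l$, for $j\in\cE$, are distinct;
\item for each $i$, the sum $\sum_{l\ne i}w_lj_l(\beta_i-\beta_l)$ takes different values on different lines in direction $i$.
\end{itemize}
This is possible because we need only avoid fewer than $W$ hyperplanes, each of which contains at most $W^{k-1}$ points of $[W]^k$.

Put $S\coloneqq kWM$ and $g\coloneqq S!\,|a_1\cdots a_k|$, so that $1\le\sigma_j\le S$ and $g\ll x^{\eta/4}$. For an integer $d_0\in[x^\eta,2x^\eta]$ with $d_0\equiv1\Mod g$, to be chosen in Step 2, define
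\[
d_j\coloneqq d_0+g\sigma_j,\qquad m_j\coloneqq-g\sum_l\beta_lw_lj_l.
\]
These are integers satisfying (i). Every prime factor of $d_j$ is coprime to $g$, and so exceeds $S>k$. The $d_j$ are pairwise coprime, since a prime dividing $g(\sigma_j-\sigma_{j'})$ with $j\ne j'$ must divide $g$. Moreover
\begin{equation}\label{eq:vertex}
d_jL_i(n_j(y))=a_i(y+m_j)+b_id_j=a_i\Big(y+\beta_id_0+g\sum_{l\ne i}w_lj_l(\beta_i-\beta_l)\Big).
\end{equation}
This polynomial has integer coefficients and depends only on the line $v=v_i(j)$. We call it $N_v(y)$, which gives (ii).

Different lines in the same direction give non-proportional polynomials, by the choice of the $w_l$. Two lines in different directions give proportional polynomials for at most one value of $d_0$. Thus the $N_v$ are pairwise non-proportional unless $d_0$ is one of at most $V^2$ exceptional values.

\emph{Step 2: the dilations.} The non-zero integer $g\prod_{i<l}(a_ib_l-a_lb_i)$ has $O(\log x)$ prime factors. We can therefore choose $sE$ distinct primes below $(\log x)^2$ that do not divide it. Assign $s$ of them to each $j\in\cE$, call these the \emph{marked} primes of $j$, and let $\pi_j$ be their product. Put $\Pi\coloneqq\prod_j\pi_j$.

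The conditions $d_0\equiv1\Mod g$ and $\pi_j\mid d_j$ for all $j$ say that $d_0=d_*+g\Pi t$ for a fixed integer $d_*$. The condition $d_0\in[x^\eta,2x^\eta]$ confines $t$ to an interval of length $x^\eta/(g\Pi)\ge x^{\eta/2}$. Each $d_j/\pi_j$ is a linear form in $t$. It is primitive, because its values are coprime to its leading coefficient $g\Pi/\pi_j$. By Lemma \ref{lem:sieve} we may fix a non-exceptional $d_0$ for which the numbers $\omega_j\coloneqq\omega(d_j)-s\ge0$ satisfy
\[
\sum_{j\in\cE}\omega_j\le\sum_{j\in\cE}\omega(d_j/\pi_j)\le C_0E\log(2E).
\]
By \eqref{eq:parameters}, the set $\cE_0\coloneqq\{j:\omega_j\le R\}$ has at least $3E/4$ elements. Also $\omega(\prod_jd_j)\le C$.

\emph{Step 3: padding the lines.} The conditions $d_j\mid y+m_j$, for $j\in\cE$, determine $y$ modulo $\prod_jd_j$. For such $y$, the number $e_v$ of primes dividing both $N_v(y)$ and $\prod_jd_j$ is therefore independent of $y$, and $e_v\le C$. For a line $v$ in direction $i$ put
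\[
t_v\coloneqq r_i+s-R-e_v,
\]
so that $0\le t_v\le r_i+s$.

Choose pairwise disjoint sets $\mathcal T_v$ of primes below $(\log x)^2$, with $|\mathcal T_v|=t_v$. We require that none of these primes divides $g\prod_jd_j$ or the resultant of two of the $N_v$. The resultants are non-zero integers of size $x^{O(1)}$. So only $O(\log x)$ primes are excluded and $O(\log x)$ are needed, and the choice is possible. We impose the congruences
\begin{equation}\label{eq:pad}
N_v(y)\equiv0\Mod p\qquad(v\in\cV,\ p\in\mathcal T_v).
\end{equation}
They are soluble because $p\nmid a_1\cdots a_k$. They imply that $p\nmid N_{v'}(y)$ for $p\in\mathcal T_v$ and $v'\ne v$.

\emph{Step 4: recording the guesses.} Let the $\gamma_{j,i}$ be given. For $j\in\cE_0$ put
\[
u_{j,i}\coloneqq R+\omega_j-\gamma_{j,i}\in\{0,\dots,2R\},
\]
and for $j\notin\cE_0$ put $u_{j,i}\coloneqq0$. Since $\sum_iu_{j,i}\le s$, there are disjoint sets $\mathcal U_{j,1},\dots,\mathcal U_{j,k}$ of marked primes of $j$ with $|\mathcal U_{j,i}|=u_{j,i}$.

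Modulo a marked prime the forms $L_1,\dots,L_k$ have distinct roots. Modulo any prime factor of $d_j$ there is a residue that is a root of none of them, since that prime exceeds $k$. Hence there is an integer $\nu_j$ such that, for all $p\mid d_j$ and $i\in[k]$,
\[
p\mid L_i(\nu_j)\quad\Longleftrightarrow\quad p\in\mathcal U_{j,i}.
\]
We impose the congruences
\begin{equation}\label{eq:record}
y\equiv-m_j+d_j\nu_j\Mod{d_j^2}\qquad(j\in\cE).
\end{equation}
They say that $n_j(y)$ is an integer congruent to $\nu_j$ modulo $d_j$.

The moduli in \eqref{eq:pad} and \eqref{eq:record} are pairwise coprime, so together these congruences define one class $y_0\Mod Q$. By \eqref{eq:range} and $V\le kE$,
\[
Q\le(3x^\eta)^{2E}(\log x)^{2V(s+\max_ir_i)}\ll x^{1/5+1/20}(\log x)^{2Vs},
\]
and so $Q\le x^{1/3}$.

\emph{Step 5: counting prime factors.} Let $y$ be as in (iii), let $j\in\cE_0$, and put $v=v_i(j)$. By (ii), a prime not dividing $d_j$ divides $L_i(n_j(y))$ exactly when it divides $N_v(y)$, while every prime factor of $d_j$ divides $N_v(y)$. The prime factors of $L_i(n_j(y))$ thus consist of
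\begin{itemize}
\item $u_{j,i}$ primes dividing $d_j$;
\item $e_v-\omega(d_j)$ primes dividing the other $d_{j'}$;
\item the $t_v$ primes of $\mathcal T_v$;
\item $\kappa_y(v)$ primes not dividing $Q$.
\end{itemize}
Their total number is
\[
(R+\omega_j-\gamma_{j,i})+(e_v-s-\omega_j)+(r_i+s-R-e_v)+\kappa_y(v)=r_i+\kappa_y(v)-\gamma_{j,i}.\qedhere
\]
\end{proof}

\subsection{Main argument}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Apply Proposition \ref{prop:config}. Take the guesses $\gamma_{j,i}$ that Lemma \ref{lem:guess} provides for $\cE_0$, and let $y_0\Mod Q$ be the corresponding class. Put $Y\coloneqq x^{1+\eta/2}$ and consider $y=y_0+Qt\in[Y,2Y]$. Then $t$ ranges over an interval of length $T=Y/Q\ge x^{2/3}$, on which $|N_v(y)|\le x^2$.

Let $\ell_v(t)$ be the primitive form obtained by dividing $N_v(y_0+Qt)$ by the greatest common divisor of its coefficients. If $v=v_i(j)$, this common divisor divides $a_iQ$. A prime factor of $a_i$ divides neither $d_j$ nor any value of the primitive form $L_i$, so it does not divide $N_v(y)$. Thus every prime factor of the common divisor divides $Q$, and $\kappa_y(v)\le\omega(\ell_v(t))$.

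By Lemma \ref{lem:sieve} there are at least $x^{1/3}$ values of $y$ for which no $N_v(y)$ vanishes and
\[
\sum_{v\in\cV}\kappa_y(v)\le C_0V\log(2V).
\]
For each such $y$, \eqref{eq:parameters} shows that $\kappa_y$ exceeds $R$ on at most $V/(4k)$ lines. By the choice of the guesses, some $j\in\cE_0$ has $\kappa_y(v_i(j))=\gamma_{j,i}$ for all $i$. For $n=n_j(y)$, formula \eqref{eq:count} then gives $\omega(L_i(n))=r_i$ for all $i$.

By Proposition \ref{prop:config}(i) we have $0<n\le3Yx^{-\eta}\le x^{1-c}$. Each $n$ arises from at most $E$ values of $y$. We therefore obtain at least $x^{1/3}/E\ge x^{1/4}$ solutions.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:mod}]
Take $M$ so large that \eqref{eq:MR} holds and $R\ge q$. Choose integers $r_i\ge C$ with $r_i\equiv\rho_i\Mod q$, and then fix $x\ge C$ so large that \eqref{eq:forms} and \eqref{eq:range} hold. Take the guesses and the class $y_0\Mod Q$ as above.

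Now let $y$ be \emph{any} sufficiently large member of this class. Apply the conclusion of Lemma \ref{lem:guess} to the least non-negative residue of $\kappa_y$ modulo $q$, which never exceeds $R$. By \eqref{eq:count}, some $n=n_j(y)$ has $\omega(L_i(n))\equiv\rho_i\Mod q$ for all $i$. We have $0<n\le y$, and each $n$ arises from at most $E$ values of $y$. Hence the lower density in question is at least $1/(EQ)$.
\end{proof}

\section{The main theorem on correlations}

In this section implied constants may depend on $k$, $B$ and $\eps$. We may assume that $\eps\le1/2$ and that $q$ is large in terms of these parameters.

\subsection{A moment estimate}

\begin{lemma}\label{lem:moment}
Let $K$ be $B$-generic. Let $\phi_1,\dots,\phi_E$ be affine bijections of $\F_q$, with no map occurring more than $2k+1$ times, and let $|c_1|,\dots,|c_E|\le1$. Let $P\subset\Z$ be an arithmetic progression with difference coprime to $q$ and $|P|\ge q^{1/2+\eps/2}$. Then, uniformly for integers $r\ge1$,
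\[
\Big(\E_{y\in P}\Big|\sum_{j=1}^Ec_jK(\phi_j(y))\Big|^{2r}\Big)^{1/(2r)}\ll\sqrt{rE}+Eq^{-\eps/(6r)}.
\]
\end{lemma}

\begin{proof}
The claim is trivial if $E<r$, so assume that $E\ge r$. Call $j,j'\in[E]$ \emph{linked} if $\phi_j\phi_{j'}^{-1}$ or its inverse lies in $\cA$. Each $j$ is linked to at most $B'\coloneqq2B(2k+1)$ indices, including itself. Expand the $2r$th power as a sum over tuples $(j_1,\dots,j_{2r})$.

Suppose first that some entry of the tuple is linked to no entry in another position. By Definition \ref{def:generic} and completion of sums, the average over $P$ of the corresponding product is
\[
\ll B^{2r}\sqrt q\,\Big(\frac1q+\frac{\log q}{|P|}\Big)\ll B^{2r}q^{-\eps/3}.
\]
There are at most $E^{2r}$ such tuples.

For any other tuple, the links define a graph on the $2r$ positions that has no isolated vertex. Two-colour a spanning forest of this graph and take the smaller colour class. This gives a set of $a\le r$ positions such that every other position is adjacent to one of them. There are at most $4^r$ choices for this set. Given the set, there are at most
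\[
E^a(rB')^{2r-a}\le(B'^2rE)^r
\]
choices for the tuple. Each such tuple contributes at most $B^{2r}$. Adding the two contributions and taking $2r$th roots proves the lemma.
\end{proof}

\subsection{Main argument}

We use the following theorem of Ford \cite{Ford}, which sharpens \cite{Erdos}. If $\epsilon(D)$ is the density of the integers having a divisor in $(D,2D]$, then
\begin{equation}\label{eq:ford}
\epsilon(D)\ll(\log D)^{-\delta}(\log\log D)^{-3/2}\qquad(D\ge3).
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:corr}]
Let $\Sigma$ denote the sum to be estimated. We may assume that $|f_i|=1$ everywhere. Indeed, for each $i$ and each prime power $p^a$, choose independently a random point of the unit circle with mean $f_i(p^a)$. These points define random multiplicative functions of modulus one, and $\Sigma$ is the expected value of the corresponding sum.

\emph{Step 1: dilation.} Put $D\coloneqq\lfloor(\log q)^{1/(k+1)}\rfloor$. Let $\cD$ be the set of integers in $(D,2D]$ with no prime factor below $(\log D)^2$. The fundamental lemma of the sieve gives
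\begin{equation}\label{eq:Dsize}
|\cD|\gg D/\log\log D.
\end{equation}
Each $d\in\cD$ has $O(\log D)$ prime factors, so it is coprime to $\prod_i(n+h_i)$ for all but $O(x/\log D)$ of the integers $n\le x$. Writing $\theta(d)\coloneqq\prod_i\overline{f_i(d)}$, we obtain
\begin{equation}\label{eq:dilated}
\Sigma=\frac1{|\cD|}\sum_{d\in\cD}\sum_{n\le x}K(n)\theta(d)\prod_{i=1}^kf_i(dn+dh_i)+O\Big(\frac x{\log D}\Big).
\end{equation}

\emph{Step 2: blocks.} Define the following sets of integers, taken without multiplicity:
\[
\cG\coloneqq\Big\{\sum_{l=1}^ku_lh_l:\ u_l\in\{0,\dots,2D\}\Big\},\qquad\cG_i\coloneqq\cG\cup(\cG+2Dh_i).
\]
Then $|\cG|\ll D^k$ and $|\cG_i|\le2|\cG|$, and $\cG+dh_i\subset\cG_i$ for all $d\in\cD$. For $y\in\Z$ put
\begin{align*}
\cE(y)&\coloneqq\{(b,d)\in\cG\times\cD:\ d\mid y+b,\ 1\le(y+b)/d\le x\},\\
\cV_i(y)&\coloneqq\{b\in\cG_i:\ y+b\text{ has a divisor in }(D,2D]\},
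\end{align*}
and set $E(y)\coloneqq|\cE(y)|$ and $V(y)\coloneqq\sum_i|\cV_i(y)|$. Note that $b+dh_i\in\cV_i(y)$ whenever $(b,d)\in\cE(y)$.

Each pair $(n,d)$ in \eqref{eq:dilated} satisfies $dn\in y+\cG$ for exactly $|\cG|$ integers $y$. Since $|h_i|\le x$, all of these have $|y|\le Y\coloneqq2(k+1)Dx$. Hence
\begin{equation}\label{eq:blocks}
\Sigma=\frac1{|\cG||\cD|}\sum_{|y|\le Y}Z(y)+O\Big(\frac x{\log D}\Big),
\end{equation}
where
\[
Z(y)\coloneqq\sum_{(b,d)\in\cE(y)}K\Big(\frac{y+b}d\Big)\theta(d)\prod_{i=1}^kf_i(y+b+dh_i).
\]

Let $\Lambda\coloneqq\operatorname{lcm}(1,\dots,2D)$. It is coprime to $q$, and $\Lambda=e^{O(D)}=q^{o(1)}$. The property of having a divisor in $(D,2D]$ is periodic modulo $\Lambda$, and $\Lambda\le Y$. Therefore
\begin{equation}\label{eq:EV}
\sum_{|y|\le Y}E(y)\le|\cG||\cD|x,\qquad\sum_{|y|\le Y}V(y)\ll\epsilon(D)|\cG|Dx.
\end{equation}

\emph{Step 3: the union bound.} Split the range $|y|\le Y$ into classes modulo $\Lambda$. Split each class further at the endpoints of the $|\cG||\cD|$ intervals defined by $1\le(y+b)/d\le x$. This gives $q^{o(1)}$ progressions $P$ of difference $\Lambda$, on each of which the sets $\cE(y)$ and $\cV_i(y)$ are constant.

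The progressions with $|P|<q^{1/2+\eps/2}$ contain $O(xq^{-\eps/3})$ integers in total. As $|Z(y)|\le B|\cG||\cD|$, they contribute $O(xq^{-\eps/3})$ to \eqref{eq:blocks}.

Let $P$ be one of the other progressions, and write $\cE,\cV_i,E,V$ for the constant values on $P$. We may suppose that $E\ge1$, and then $V\ge1$. The sum $Z(y)$ is linear in each of the $k$ vectors $(f_i(y+b))_{b\in\cV_i}$. The real and imaginary parts of each vector are convex combinations of vectors with entries $\pm1$. So for $y\in P$ we have $|Z(y)|\le2^k\max_\xi|Z_\xi(y)|$, where
\[
Z_\xi(y)\coloneqq\sum_{(b,d)\in\cE}K\Big(\frac{y+b}d\Big)\theta(d)\prod_{i=1}^k\xi_i(b+dh_i)
\]
and $\xi$ runs over the $2^V$ tuples of functions $\xi_i\colon\cV_i\to\{-1,1\}$.

Suppose that two pairs $(b,d),(b',d')\in\cE$ define the same affine map $y\mapsto(y+b)/d$ of $\F_q$. Then $d=d'$ and $dq\mid b-b'$. Since $|h_i|\le q$, the diameter of $\cG$ is at most $2kDq$, so each map occurs at most $2k+1$ times. We may thus apply Lemma \ref{lem:moment} with $r=V$, and H\"older's inequality gives
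\[
\E_{y\in P}|Z(y)|\le2^k\Big(\sum_\xi\E_{y\in P}|Z_\xi(y)|^{2V}\Big)^{1/(2V)}\ll\sqrt{VE}+Eq^{-\eps/(6V)}.
\]
Here $V\ll D^k$, $E\ll D^{k+1}$ and $\log q\ge D^{k+1}$. The last term is therefore $O(1)$, and it can be absorbed into $\sqrt{VE}$.

Summing over $P$, and using the Cauchy--Schwarz inequality with \eqref{eq:EV}, we conclude that
\[
\Sigma\ll\frac1{|\cG||\cD|}\sum_{|y|\le Y}\sqrt{V(y)E(y)}+\frac x{\log D}\ll x\Big(\frac{\epsilon(D)D}{|\cD|}\Big)^{1/2}+\frac x{\log D}.
\]
By \eqref{eq:ford} and \eqref{eq:Dsize} this is $O(x(\log D)^{-\delta/2})$. As $\log D\gg\log\log q$, the theorem follows.
\end{proof}

\section{Obstructions}\label{sec:obstructions}

The lower bound for the $r_i$ in Theorem \ref{thm:main} has to grow with $k$. One of any $k$ consecutive integers is divisible by the largest primorial not exceeding $k$, and so has at least $(1+o(1))\log k/\log\log k$ distinct prime factors.

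Step 4 in the proof of Proposition \ref{prop:config} uses that $\omega(p^2)\ne2\omega(p)$. Some such property is needed. The completely multiplicative function with $f(3)=1$ and $f(p)=\left(\frac p3\right)$ for $p\ne3$ takes both signs at infinitely many primes. Yet it is never constant on three consecutive integers, because they include one congruent to $1$ and one congruent to $2$ modulo $3$. A version of Theorem \ref{thm:mod} for the Liouville function would have to distinguish it from such modified characters, and our construction does not do so.

Finally, the condition on $P$ in Corollary \ref{cor:trace}(ii) cannot simply be dropped. If $P(n)=\prod_i(n+h_i)$ with $h_i\ge0$, and $f_i=\overline\chi$ for all $i$, then there is no cancellation.

\section{Proofs of the applications}

\begin{proof}[Proof of Corollary \ref{cor:consecutive}]
Apply Theorem \ref{thm:main} with $L_i(n)=n+X+i$ and $x=X+k$. For large $X$ this gives the first claim, with $c/2$ in place of $c$. For the second claim take $L_i(n)=n+i$ and $x=(C'r)^{C'r}$, where $C'$ is large in terms of $k$. Then $\log x/\log\log x\ge C'r/2$, so \eqref{eq:range} holds.
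\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:goldbach}]
Apply Theorem \ref{thm:main} to the forms $n$, $N-n$ and $N+n$, with $x=N$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:trace}]
We verify Definition \ref{def:generic} in each case.

(i) The function $\Kl_2$ is real and bounded by $2$. Let $\cA$ consist of the identity alone, so that $\phi_1$ occurs exactly once among $\phi_1,\dots,\phi_m$. Let $U$ be the affine line with the zeros of the $\phi_j$ removed. Up to sign, the summand in Definition \ref{def:generic} is the trace function on $U$ of
\[
\mathcal F\coloneqq\phi_1^*\mathcal K\ell_2\otimes\dots\otimes\phi_m^*\mathcal K\ell_2\otimes\mathcal L_{\psi(uX)}.
\]
Here $\mathcal K\ell_2$ is the normalised Kloosterman sheaf and $\mathcal L_{\psi(uX)}$ is the Artin--Schreier sheaf with trace function $e(ut/q)$.

Fouvry, Kowalski and Michel \cite[Theorem 1.5 and Section 3]{FKMproducts} show that $H^2_c(U\times\overline{\F}_q,\mathcal F)=0$ whenever some $\phi_j$ occurs with odd multiplicity. The sheaf $\mathcal F$ is lisse on $U$, pure of weight $0$ and of rank $2^m$. It is tame at the finite points, and its breaks at infinity are at most $1$. The Euler--Poincar\'e formula therefore gives $\dim H^1_c\le m2^m$. By Deligne's theorem the sum over $U(\F_q)$ is at most $m2^m\sqrt q$ in absolute value. The removed points contribute at most $m2^m$, so the total is at most $8^m\sqrt q$.

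(ii) Let $\alpha\notin\F_q$ be a simple root of $P$. Let $\cA$ be the set of affine bijections over $\F_q$ that send some root of $P$ to $\alpha$. Such a root lies outside $\F_q$, and so determines the map. Hence $|\cA|\le\deg P$.

If $\phi_1\phi_j^{-1}\notin\cA$ for all $j\ge2$, then $\phi_1^{-1}(\alpha)$ is a simple root of $P\circ\phi_1$ and is not a root of any other $P\circ\phi_j$. Let $\ell\ge2$ be the order of $\chi$. The product in Definition \ref{def:generic} equals $\chi(F(t))$, where $F=\prod_j(P\circ\phi_j)^{e_j}$ with $e_j\in\{1,\ell-1\}$. The polynomial $F$ has a root whose multiplicity is not divisible by $\ell$, and it has at most $m\deg P$ distinct roots. Weil's bound for mixed character sums (see \cite[Chapter 11]{IK}) shows that the sum is at most $m(\deg P)\sqrt q\le(2\deg P)^m\sqrt q$ in absolute value.
\end{proof}

\end{document}
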